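\documentclass[11pt]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,citecolor=blue,urlcolor=blue,linkcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\PP}{\mathbf{P}}
\newcommand{\EE}{\mathbf{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\tp}{\operatorname{top}}
\newcommand{\lr}{\leftrightarrow}
\newcommand{\nlr}{\nleftrightarrow}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[Heaviness and tiltability]{Bernoulli-percolation clusters become heavy\\ at the tiltability threshold}
\author{Claude}
\date{Autonomous unpublished manuscript}

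\begin{abstract}
We locate the heaviness transition of Bernoulli bond percolation on every graph $G$ with a closed, quasi-transitive, nonunimodular group of automorphisms $\Gamma$. If $G$ is quasi-isometric to a tree and $\Gamma$ is amenable, then $p_h=1$. In all other cases $p_h$ equals Hutchcroft's tiltability threshold $p_t<1$, and at $p_h$ there are infinitely many infinite clusters, all of them light. This answers a question of Tang (2019). The transition then has a universal critical exponent: the total weight of a cluster at $p_h$ has tail $k^{-1/2+o(1)}$. As an application, if $G$ is one-ended and $\Gamma$ is amenable, then $p_u$ is less than one and equals the $\ell^2$-boundedness threshold, and uniqueness fails at $p_u$.
\end{abstract}

\maketitle

\section{Introduction}

Let $G=(V,E)$ be an infinite, connected, locally finite graph, possibly with multiple edges, and let $\PP_p$ be the law of Bernoulli$(p)$ bond percolation on $G$. We write $C(x)$ for the cluster of $x$ and put $\tau_p(x,y):=\PP_p(x\lr y)$. The two classical thresholds are
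\begin{align*}
p_c&:=\inf\{p:\text{there is an infinite cluster $\PP_p$-a.s.}\},\\
p_u&:=\inf\{p:\text{there is exactly one infinite cluster $\PP_p$-a.s.}\}.
\end{align*}
Benjamini and Schramm \cite{BS} conjectured that $p_c<p_u$ on nonamenable quasi-transitive graphs. Hutchcroft \cite{H20} proved this when $\Aut(G)$ has a quasi-transitive nonunimodular subgroup, and the general case is treated in the recent preprint \cite{OAIu}. This paper is about a third transition, which is particular to the nonunimodular setting.

Throughout, $\Gamma\subset\Aut(G)$ is closed, quasi-transitive and nonunimodular, and $m(x)$ is the left Haar measure of the stabilizer of $x$. A cluster $K$ is \emph{heavy} if $\sum_{x\in K}m(x)=\infty$, and \emph{light} otherwise. H\"aggstr\"om, Peres and Schonmann \cite{HPS} introduced the \emph{heaviness threshold}
\[
p_h=p_h(G,\Gamma):=\inf\{p:\text{there is a heavy cluster $\PP_p$-a.s.}\}.
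\]
Above $p_h$, infinite clusters resemble those of a unimodular graph. In particular, Tang \cite{Tang}, building on work of Tim\'ar \cite{Timar}, proved that they are indistinguishable.

The quantitative theory of light clusters in \cite{H20} is based on a different threshold. Define
\[
p_c(\lambda):=\sup\Big\{p:\sum_{y\in V}\tau_p(x,y)\,m(y)^{\lambda}<\infty\Big\},\qquad p_t:=p_c(1/2).
\]
These numbers do not depend on $x$, and $p_c(\lambda)=p_c(1-\lambda)\le p_t$ for all $\lambda\in\mathbb R$. One calls $p_t$ the \emph{tiltability threshold}. Hutchcroft proved that
\[
p_c<p_t\le p_h\le p_u,
\]
and that the triangle condition holds below $p_t$. This left three questions about the heaviness transition. Is there a phase between $p_t$ and $p_h$? When is $p_h<1$? What do the clusters look like at $p_h$?

Partial answers are known. On regular trees, both $p_t<p_h$ and $p_t=p_h$ occur, depending on the group \cite[Section 8.1]{H20}. Hutchcroft and Pan \cite{HP} proved $p_t=p_h$ for the product of a regular tree with an infinite amenable Cayley graph and for the lamplighter graph over a tree, with the group fixing an end of the tree. Their proof uses the symmetries of the tree. Tang \cite[Proposition 4.7]{Tang} showed that there cannot be infinitely many heavy clusters at $p_h$. He asked whether one can have $p_h=p_u<1$ with a unique, hence heavy, infinite cluster at $p_h$ \cite[Question 7.1]{Tang}. Terlov and Tim\'ar \cite[Theorem 1.8]{TT} proved that if $\Gamma$ is transitive and nonamenable, then $p_h<1$ and there is no heavy cluster at $p_h$.

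We answer the three questions for all pairs $(G,\Gamma)$.

\begin{theorem}\label{thm:main}
Suppose $\Gamma\subset\Aut(G)$ is closed, quasi-transitive and nonunimodular.
\begin{enumerate}
\item If $G$ is quasi-isometric to a tree and $\Gamma$ is amenable, then $p_t<p_h=1$.
\item In every other case $p_h=p_t<1$. Moreover, $\PP_{p_h}$-a.s.\ there are infinitely many infinite clusters and all of them are light.
\end{enumerate}
\end{theorem}

We call $(G,\Gamma)$ \emph{exceptional} if it is as in (1). Part (2) is a sharpness theorem: almost sure finiteness of the cluster weights at some parameter forces $\sum_{y\in C(x)}m(y)^{1/2}$ to have finite mean at every smaller parameter. It also shows that the answer to Tang's question is no.

Our second result is that the transition has the same critical exponent on every graph. It holds at $p_t$ for all pairs, and so at $p_h$ whenever $p_h<1$.

\begin{theorem}\label{thm:exponent}
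Suppose $\Gamma\subset\Aut(G)$ is closed, quasi-transitive and nonunimodular. For every $x\in V$, as $k\to\infty$,
\[
\PP_{p_t}\Big(\sup_{y\in C(x)}m(y)\ge k\Big)=k^{-1/2+o(1)},\qquad
\PP_{p_t}\Big(\sum_{y\in C(x)}m(y)\ge k\Big)=k^{-1/2+o(1)},
\]
and the first probability is $O(k^{-1/2})$. Furthermore, $p_c(\lambda)<p_t$ for every $\lambda\ne1/2$.
\end{theorem}

When $\Gamma$ is amenable, $p_h=p_u$, and Theorem \ref{thm:main} describes the uniqueness transition. Let $p_{2\to2}$ be the supremum of those $p$ for which the matrix $\tau_p$ is a bounded operator on $\ell^2(V)$.

\begin{corollary}\label{cor:pu}
Suppose $\Gamma\subset\Aut(G)$ is closed, quasi-transitive, nonunimodular and amenable, and that $G$ is not quasi-isometric to a tree (for example, $G$ is one-ended). Then
\[
p_t=p_{2\to2}=p_h=p_u<1,
\]
and there are infinitely many infinite clusters $\PP_{p_u}$-a.s. For every $p<p_u$, the function $\tau_p(x,y)$ decays exponentially in the distance between $x$ and $y$.
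\end{corollary}

This contains the equalities of \cite{HP} and Schonmann's theorem \cite{Sch} on nonuniqueness at $p_u$ for the product of a tree with $\mathbb Z$. It also applies to the nonunimodular Diestel--Leader graphs.

We now describe the proofs. Think of $\log m(x)$ as the height of $x$, and suppose a cluster climbs by $t$ with probability about $e^{-\alpha t}$. We estimate in two ways the probability that two given vertices lie in distinct clusters that both climb by $t$. For almost every $p<p_h$, a mass transport shows that it is $O(e^{-t})$. On the other hand, we can steer the two clusters along two ascending random walks. If the walks can be kept apart at subexponential cost, we get a lower bound of order $e^{-2\alpha t-o(t)}$, and so $\alpha\ge1/2$. If they cannot, we use the walk to build a tree quasi-isometric to $G$. The second half of the argument shows that $\alpha>1/2$ implies $p<p_t$. It involves no change of $p$, so it can also be applied at $p_t$ to identify the exponent.

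The role of the value $1/2$ goes back to the backscattering principle of Lalley and Sellke \cite{LS}, versions of which appear for percolation in \cite{Sch,HP}. The exponent $\alpha$ was introduced in \cite{H20}. Other borrowed ideas are credited where they are used. Theorem \ref{thm:exponent} uses the recently proved Kozma--Nitzan inequality, while Theorem \ref{thm:main} and Corollary \ref{cor:pu} do not.

Section \ref{sec:prelim} contains notation and preliminary results. In Section \ref{sec:walks} we study pairs of ascending random walks. We bound $\alpha$ in the light phase in Section \ref{sec:light}, and prove the criterion for $p<p_t$ in Section \ref{sec:criterion}. The main theorems are proved in Section \ref{sec:proofs}, and Section \ref{sec:examples} gives examples and questions.

\section{Preliminary}\label{sec:prelim}

We write $d$ for the graph distance and $B(x,r)$ for balls. Constants $c,C\in(0,\infty)$ may change from line to line. They may depend on $(G,\Gamma)$ and on the percolation parameters. Unless indicated, they do not depend on vertices or on the normalization of the Haar measure.

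We use the Harris and BK inequalities \cite{Grimmett}, and the monotone coupling $\omega_p=\{e:U_e\le p\}$, where the $U_e$ are independent and uniform on $[0,1]$. Given $C(x)$, the edges with no endpoint in $C(x)$ are still independent Bernoulli$(p)$ variables. For $A\subset V$, the function $p\mapsto\PP_p(x\lr A)$ is left-continuous, being a supremum of increasing continuous functions.

\subsection*{Heights and mass transport}
The following is \cite[Proposition 2.2 and Lemma 2.3]{H20}; see also \cite[Section 3]{Tang}.

\begin{proposition}
There is a probability vector $(a_O)$ with positive entries, indexed by the orbits of $\Gamma$, with the following properties. The function $w(x):=a_{\Gamma x}m(x)$ is harmonic for simple random walk, and $\Delta(x,y):=w(y)/w(x)$ is invariant under the diagonal action of $\Gamma$. If $\rho$ is chosen from a set of orbit representatives with law $(a_O)$, then every diagonally invariant $f:V^2\to[0,\infty]$ satisfies
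\begin{equation}\label{eq:tmtp}
\mathbb E\sum_{x}f(\rho,x)=\mathbb E\sum_x f(x,\rho)\Delta(\rho,x).
\end{equation}
\end{proposition}

Since $w/m$ takes finitely many values, we may replace $m$ by $w$ in all the statements of the introduction. The \emph{height} of a vertex is $h(x):=\log w(x)$. The height $h(e)$ of an edge is the smaller of the heights of its endpoints. Each $\gamma\in\Gamma$ adds a constant to $h$, and by nonunimodularity this constant is not always zero. Put
\[
t_0:=\max_{x\sim y}|h(x)-h(y)|,\qquad V_{\ge t}:=\{x:h(x)\ge t\},\qquad L_{s,t}:=\{x:s\le h(x)<t\},
\]
and define $V_{<t}$ and $V_{\le t}$ in the same way. A light cluster has finitely many vertices in each $V_{\ge t}$. The existence of a heavy cluster is a tail event, so all clusters are light a.s.\ when $p<p_h$. Let
\[
\chi_p:=\max_{x}\sum_y\tau_p(x,y)\Delta(x,y)^{1/2},
\]
so that $p_t=\sup\{p:\chi_p<\infty\}$. If $\chi_p<\infty$, then all clusters are light a.s.

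\begin{theorem}\label{thm:known}
\leavevmode
\begin{enumerate}
\item $p_c<p_t\le p_h\le p_u$ \cite{H20}, and $p_t\le p_{2\to2}\le p_u$ \cite[proof of Theorem 2.9]{H19}.
\item If there are infinitely many infinite clusters $\PP_{p_h}$-a.s., then a.s.\ they are all light \cite[Proposition 4.7]{Tang}.
\item If $\Gamma$ is amenable, then $p_h=p_u$ \cite[Corollary 5.8]{Timar}, \cite{TT}.
\end{enumerate}
\end{theorem}

Part (3) is usually stated for transitive groups, so we recall the argument. If $p_h<p_u$, then by \cite[Propositions 4.3 and 4.6, Corollary 4.8]{Tang} some connected subgraph of $G$ has infinitely many infinite clusters for some $p$, and a closed unimodular subgroup of $\Gamma$ acts on it quasi-transitively. If $\Gamma$ is amenable, this subgraph is amenable \cite{SW,Sal}, contrary to the Burton--Keane theorem \cite[Chapter 7]{LP}.

\begin{lemma}\label{lem:paths}
\leavevmode
\begin{enumerate}
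\item For every $s>0$, each vertex starts a path, of length bounded in terms of $s$, along which $h$ is nondecreasing and gains at least $s$. The same holds for $-h$.
\item There is $\ell<\infty$ such that every $x$ is joined to every orbit by a path in $V_{\ge h(x)}$ of length at most $\ell$. For some orbit $W$, the path to $W$ can always be chosen so that its last vertex is strictly higher than all its earlier vertices.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let $A$ be the set of vertices reached from $x$ by paths with nondecreasing height. Suppose they all have height $h(x)$. Then no vertex of $A$ has a higher neighbor, and by harmonicity none has a lower neighbor. So $A=V$ and $h$ is constant, which is false. Thus some nondecreasing path gains height. By quasi-transitivity its length can be bounded above, and its gain below, uniformly in $x$. Now concatenate such paths. The proof for $-h$ is the same.

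(2) Let $d_0$ be such that every vertex is within distance $d_0$ of every orbit. For the first claim, climb by $d_0t_0$ and then follow a shortest path to the orbit. For the second, let $o$ have a strictly lower neighbor and put $W:=\Gamma o$. From $o$, step to this neighbor, descend by a further $d_0t_0$, and follow a shortest path to any given orbit. After reversing and translating these paths, we see that every vertex starts a path of length at most some $\ell'$ that ends in $W$, strictly above its earlier vertices. Precede this path by a climb of $\ell't_0$ from $x$.
\end{proof}

We fix $\ell$ and $W$ as in the lemma.

\subsection*{Two kinds of sprinkling}
Let $G'$ be a subgraph of $G$, and let $p_e\le p<1$ for each edge $e$ of $G'$. Let $\tau^{G'}$ and $\tau'$ be the two-point functions on $G'$ for the parameters $p$ and $(p_e)$, respectively. Let $D(y,z)$ be the sum of $\delta_e:=(p-p_e)/(1-p_e)$ over the edges of $G'$ joining $y$ and $z$. Bernoulli$(p)$ percolation is the union of independent percolations with parameters $(p_e)$ and $(\delta_e)$. Cutting a simple open path at the edges that are not open in the first of these, and applying the BK inequality, we get the entrywise matrix inequality
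\begin{equation}\label{eq:resolvent}
\tau^{G'}\le\sum_{k\ge0}(\tau'D)^k\tau'.
\end{equation}

The next lemma is known; compare \cite{H16,H20}.

\begin{lemma}\label{lem:pt}
We have $\inf_{x,y}\tau_{p_t}(x,y)=0$, $p_t<1$ and $\chi_{p_t}=\infty$.
\end{lemma}

\begin{proof}
For $p<p_t$, $\gamma\in\Gamma$ and $k\ge1$, the Harris inequality gives
\[
\big(\tau_p(x,\gamma x)\Delta(x,\gamma x)^{1/2}\big)^k\le\tau_p(x,\gamma^kx)\Delta(x,\gamma^kx)^{1/2}\le\chi_p .
\]
Hence $\tau_p(x,\gamma x)\le\Delta(x,\gamma x)^{-1/2}$, and by left-continuity this also holds at $p_t$. Since $\Delta(x,\gamma x)$ is unbounded, the first two claims follow. Finally, suppose $\chi_p<\infty$ with $p<1$. Then \eqref{eq:resolvent} gives $\chi_{p+\eps}\le\sum_{k\ge0}(C\eps)^k\chi_p^{k+1}$, which is finite for small $\eps$. So $p<p_t$.
\end{proof}

For $t>0$ define
\[
q_p(t):=\min_x\PP_p\big(x\lr V_{\ge h(x)+t}\big),\qquad
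b_p(t):=\min_x\PP_p\big(x\lr V_{\ge h(x)+t}\text{ inside }V_{\ge h(x)}\big).
\]
By Lemma \ref{lem:paths}(2) and the Harris inequality,
\begin{equation}\label{eq:minmax}
\PP_p\big(x\lr V_{\ge h(x)+t}\big)\le p^{-\ell}q_p(t)\qquad\text{for all }x\in V.
\end{equation}
The event in the definition of $b_p(s)$ depends only on the edges with $h(x)\le h(e)<h(x)+s$. If these edges join $x$ to a vertex $z\in V_{\ge h(x)+s}$, then the edges inside $V_{\ge h(z)}$ have not been examined. Thus $b_p(s+t)\ge b_p(s)b_p(t)$. By Fekete's lemma, the \emph{ascent exponent}
\[
\alpha(p):=-\lim_{t\to\infty}\frac1t\log b_p(t)\in[0,\infty)
\]
exists for $p>0$. Increasing events satisfy $\PP_{p^\theta}(A)\le\PP_p(A)^\theta$ for $\theta\ge1$ \cite[Theorem 2.38]{Grimmett}. As in \cite{H20,HP}, it follows that
\begin{equation}\label{eq:strict}
\alpha(p^\theta)\ge\theta\alpha(p)\qquad(\theta\ge1).
\end{equation}

The exponent $\alpha$ also controls paths that descend before they climb. The proof uses sprinkling in the manner of Grimmett and Marstrand \cite{GM}.

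\begin{lemma}\label{lem:sprinkle}
If $0<p<p'<1$, then $q_p(t)\le4(p'-p)^{-1}e^{-\alpha(p')t}$ for all $t>0$.
\end{lemma}

\begin{proof}
On any locally finite graph, for vertex sets $A,B$ and parameters $a<a'$,
\begin{equation}\label{eq:weakglue}
\PP_{a'}(x\lr B)\ge(a'-a)\,\PP_a(x\lr A)\inf_{z\in A}\PP_a(z\lr B).
\end{equation}
To see this, condition on the $\omega_a$-cluster $K$ of $x$, and suppose that it contains some $z\in A$ but misses $B$. A path from $z$ to $B$ avoids $K$ after its last exit from $K$. So, with conditional probability at least $\PP_a(z\lr B)$, the outer endpoint of some boundary edge of $K$ is joined to $B$ in $\omega_a$ off $K$. Given $\omega_a$, that edge lies in $\omega_{a'}$ with probability at least $a'-a$. This proves \eqref{eq:weakglue}.

Let $\eps:=p'-p$ and $p_k:=p'-2^{-k}\eps$. Fix $s>0$ and put
\[
u_k:=\min_x\PP_{p_k}\big(x\lr V_{\ge h(x)+2^kt}\text{ inside }V_{\ge h(x)-s}\big).
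\]
Apply \eqref{eq:weakglue} inside $V_{\ge h(x)-s}$ with $A=V_{\ge h(x)+2^kt}$ and $B=V_{\ge h(x)+2^{k+1}t}$. This gives $u_{k+1}\ge2^{-k-1}\eps u_k^2$, so that
\[
u_k^{2^{-k}}\ge u_0\prod_{j\ge1}(2^{-j}\eps)^{2^{-j}}=\eps u_0/4.
\]
By Lemma \ref{lem:paths}(1) and the Harris inequality, $b_{p'}(2^kt)\ge c(s)u_k$. Taking $2^k$-th roots and letting $k\to\infty$ gives $\eps u_0/4\le e^{-\alpha(p')t}$. Finally, $u_0\to q_p(t)$ as $s\to\infty$.
\end{proof}

\section{Two ascending random walks}\label{sec:walks}

This section involves no percolation. It is where the exceptional pairs arise.

\begin{definition}
An \emph{ascending kernel} is a $\Gamma$-invariant Markov kernel $\Pi$ on the orbit $W$ for which there are $r<\infty$ and $H>0$ such that $\Pi(x,z)>0$ implies $d(x,z)\le r$ and $h(z)=h(x)+H$. Let $X,Y$ be independent $\Pi$-chains started at $x,y\in W$. We put
\[
s_n^M(x,y):=\mathbb P\big(d(X_i,Y_j)>M\text{ for all }0\le i,j\le n\big).
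\]
\end{definition}

\begin{proposition}\label{prop:walks}
Suppose $(G,\Gamma)$ is not exceptional. Then for every ascending kernel and every $M>0$, there are $x,y\in W$ such that $\sum_ns_n^M(x,y)=\infty$.
\end{proposition}

This is related to the work of Jaworski, Rosenblatt and Willis \cite{JRW} on random walks whose concentration functions do not tend to zero. We give a direct proof.

\begin{proof}
Assume that $\sum_ns_n^M(x,y)<\infty$ for all $x,y\in W$. We show that $(G,\Gamma)$ is exceptional. Write $f_n^x:=\Pi^n(x,\cdot)$ and $a_n:=\|f_n^x\|_2$. This norm does not depend on $x\in W$.

\smallskip
\textit{Step 1}: $a_n$ does not tend to zero.
Start $X$ and $Y$ at the same height. If $d(X_i,Y_j)\le M$, then $|i-j|H\le Mt_0$. Hence $d(X_k,Y_k)\le M':=M+rMt_0/H$ for $k=\max\{i,j\}$. By our assumption, the first time $k$ with $d(X_k,Y_k)\le M'$ therefore has finite mean. There are finitely many orbits of pairs at distance at most $M'+2r$, so the gaps between successive such times have uniformly bounded conditional means. For $X_0=Y_0=x$, Markov's inequality then gives
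\[
\sum_{n\le N}\mathbb P\big(d(X_n,Y_n)\le M'\big)\ge cN
\]
for some $c>0$ and all $N$. On the other hand,
\[
\mathbb P\big(d(X_n,Y_n)\le M'\big)=\sum_{d(u,v)\le M'}f_n^x(u)f_n^x(v)\le a_n^2\max_u|B(u,M')|.
\]
The claim follows.

\smallskip
\textit{Step 2}: The walk is deterministic up to a bounded error.
Since $f_{n+1}^x=\sum_z\Pi(x,z)f_n^z$, we have
\[
\sum_z\Pi(x,z)\|f_n^z-f_{n+1}^x\|_2^2=a_n^2-a_{n+1}^2.
\]
So $a_n$ decreases, and by Step 1 its limit is positive. The positive entries of $\Pi$ take finitely many values, so we also get
\[
\eps_n:=\sup_{x,z:\,\Pi(x,z)>0}\|f_n^z-f_{n+1}^x\|_\infty\longrightarrow0.
\]
Let $c_{n,1}\ge c_{n,2}\ge\cdots$ be the values of $f_n^x$ in decreasing order. The sum of the $j$ largest entries of a vector is a convex function of the vector, so $c_{n,1}+\dots+c_{n,j}$ is nonincreasing in $n$. Hence each $c_{n,j}$ has a limit $c_j$. We have $\sum_jc_j\le1$ and $c_1\ge\lim a_n^2>0$, so $c_j>c_{j+1}$ for some $j$. Put $\kappa:=(c_j+c_{j+1})/2$ and
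\[
F_n(x):=\{v:f_n^x(v)>\kappa\}.
\]
For large $n$, the values of $f_n^x$ stay a fixed distance away from $\kappa$. As $\eps_n\to0$, there is $n_0$ such that for all $n\ge n_0$ the set $F_n(x)$ is nonempty and
\begin{equation}\label{eq:F}
F_n(z)=F_{n+1}(x)\qquad\text{whenever }\Pi(x,z)>0.
\end{equation}

Call $x,y\in W$ equivalent if $F_n(x)=F_n(y)$ for all $n\ge n_0$, and let $\Omega$ be the set of classes. The relation is $\Gamma$-invariant, and $\Gamma$ acts transitively on $\Omega$. The set $F_{n_0}(x)$ lies in $B(x,n_0r)$, at height $h(x)+n_0H$. So each class has constant height and diameter at most $d_1:=2n_0r$. By \eqref{eq:F}, the class of $X_{i+1}$ is determined by the class of $X_i$. This defines a $\Gamma$-equivariant map $\sigma:\Omega\to\Omega$ which raises heights by $H$.

Join each $\xi\in\Omega$ to $\sigma\xi$. The resulting graph is locally finite. It is a forest, because a lowest vertex of a cycle would have two higher neighbors.

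\smallskip
\textit{Step 3}: The forest has finitely many trees.
For any $\xi,\zeta\in\Omega$, the rays $(\sigma^i\xi)_{i\ge0}$ and $(\sigma^j\zeta)_{j\ge0}$ come within distance $M$ of each other in $G$. Otherwise we would have $s_n^M(x,y)=1$ for all $n$, for $x\in\xi$ and $y\in\zeta$. There are finitely many orbits of pairs of classes with $d(\xi,\zeta)\le M$. Applying the previous observation to $(\sigma\xi,\sigma\zeta)$, we find $N$ such that each of these pairs satisfies $d(\sigma^i\xi,\sigma^j\zeta)\le M$ for some $1\le i,j\le N$.

By iteration, for arbitrary $\xi,\zeta$ and all large $i$, every vertex of $\sigma^i\xi$ is within distance $M'':=Nr+d_1+M$ of the ray from $\zeta$. Given finitely many trees, we can therefore find a ball of radius $M''$ that meets a class from each of them. So there are at most $\max_u|B(u,M'')|$ trees.

\smallskip
\textit{Step 4}: $(G,\Gamma)$ is exceptional.
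Let $\mathcal T$ be one of the trees and let $\Gamma'$ be its stabilizer. This subgroup is open and has finite index in $\Gamma$. It acts transitively on $\mathcal T$ and quasi-transitively on $G$. Map each class in $\mathcal T$ to one of its vertices. This map is Lipschitz, and every vertex of $G$ is within bounded distance of its image. For each $R$, the pairs of classes in $\mathcal T$ at distance at most $R$ in $G$ form finitely many $\Gamma'$-orbits, so they are at bounded distance in $\mathcal T$. By subdividing geodesics of $G$, we conclude that the map is a quasi-isometry.

Let $\Gamma_0'$ consist of the elements of $\Gamma'$ that preserve $h$. It is an open normal subgroup with abelian quotient. Fix $\xi\in\mathcal T$. If $\gamma\in\Gamma'_0$, then $\xi$ and $\gamma\xi$ have the same height and lie in the same tree, so $\sigma^n\xi=\sigma^n\gamma\xi=\gamma\sigma^n\xi$ for large $n$. Thus $\Gamma_0'$ is the increasing union of the stabilizers of the finite sets $\sigma^n\xi$, and these stabilizers are compact. Hence $\Gamma_0'$, $\Gamma'$ and $\Gamma$ are amenable.
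\end{proof}

\section{The Ascent Exponent of Light Clusters}\label{sec:light}

Let $S_t(x,y)$ be the event that $C(x)\ne C(y)$ and that both clusters meet $V_{\ge t}$. We first bound its probability from above. As in \cite{AKN}, the point is that such events govern the rate at which the number of clusters decreases with $p$.

\begin{lemma}\label{lem:twoarm}
For Lebesgue-almost every $p\in(0,p_h)$ the following holds. For all $x,y\in V$,
\[
\PP_p\big(S_t(x,y)\big)=O(e^{-t})\qquad\text{as }t\to\infty.
\]
\end{lemma}

\begin{proof}
Fix $p_1<p_h$ and use the monotone coupling. For $t\in\mathbb R$ let $E_t:=\{e:h(e)<t\}$. Let $K_t(x)$ be the cluster of $x$ in $\omega_{p_1}\cap E_t$, and let $A_t(x):=K_t(x)\cap L_{t,t+t_0}$. The set $A_t(x)$ is finite because the clusters of $\omega_{p_1}$ are light.

Call $e\in E_t$ \emph{$t$-merging} if $U_e\le p_1$ and the endpoints of $e$ lie in distinct clusters of $\{e'\in E_t:U_{e'}<U_e\}$, both of which meet $L_{t,t+t_0}$. As $p$ increases to $p_1$, the partition of $A_t(x)$ by the clusters of $\omega_p\cap E_t$ becomes strictly coarser at the label of each $t$-merging edge of $K_t(x)$. So $K_t(x)$ contains at most $|A_t(x)|$ such edges.

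Let $M_t(x)$ be the number of $t$-merging edges incident to $x$, and put
\[
f(y,x):=\EE\int_{\mathbb R}M_t(x)\frac{\one_{\{y\in A_t(x)\}}}{|A_t(x)|}\,dt,
\]
with $0/0=0$. This function is diagonally invariant. A vertex $y$ lies in $L_{t,t+t_0}$ for $t$ in an interval of length $t_0$, so $\sum_xf(y,x)\le2t_0$. By \eqref{eq:tmtp},
\[
2t_0\ge\mathbb E\sum_yf(y,\rho)\Delta(\rho,y)\ge\mathbb E\int_{\mathbb R}e^{t-h(\rho)}\,\EE[M_t(\rho)]\,dt.
\]
Let $e$ be an edge with endpoints $x,y$, and let $t>h(x)+t_0$. A path from $x$ or $y$, stopped when it first reaches $V_{\ge t}$, lies in $E_t$ and ends in $L_{t,t+t_0}$. Conditioning on $U_e$, we see that $e$ is $t$-merging with probability at least $\int_0^{p_1}\PP_p(S_t(x,y))\,dp$. Hence
\[
\int_0^{p_1}\int_{h(x)+t_0}^\infty e^t\,\PP_p\big(S_t(x,y)\big)\,dt\,dp<\infty.
\]
The inner integral is thus finite for almost every $p<p_1$. Since $S_t(x,y)$ decreases with $t$, this proves the lemma for neighbors $x,y$.

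For general $x,y$, fix a path $e_1,\dots,e_n$ from $x$ to $y$. Given $\omega\in S_t(x,y)$, let $j$ be least such that $x\lr y$ in $\omega\cup\{e_1,\dots,e_j\}$. Then $\omega\cup\{e_1,\dots,e_{j-1}\}$ belongs to $S_t(u_j,v_j)$, where $u_j,v_j$ are the endpoints of $e_j$. Therefore $\PP_p(S_t(x,y))\le p^{-n}\sum_j\PP_p(S_t(u_j,v_j))$.
\end{proof}

For the lower bound we break an ascent into steps of equal height. Given $r$, $H$ and $x\in W$, let $Q_x$ be the set of edges $e$ that have both endpoints in $B(x,r)$ and satisfy $h(x)\le h(e)<h(x)+H$. Let $\mathcal E_x$ be the event that the open edges of $Q_x$ join $x$ to a vertex of $W$ at height exactly $h(x)+H$.

\begin{lemma}\label{lem:block}
Let $p\in(0,1)$ and $\eps>0$. There are pairs $(r,H)$, with $H$ arbitrarily large, such that $\PP_p(\mathcal E_x)\ge e^{-(\alpha(p)+\eps)H}$ for $x\in W$.
\end{lemma}

\begin{proof}
Choose $R$ with $b_p(R)>e^{-(\alpha(p)+\eps/2)R}$. There is $r_0$ such that each vertex $v$ is joined to $V_{\ge h(v)+R}$ inside $V_{\ge h(v)}$ by an open path of length at most $r_0$ with probability at least $e^{-(\alpha(p)+\eps/2)R}$. Starting from $x$, make $k$ such ascents in succession. Then require that the path to $W$ given by Lemma \ref{lem:paths}(2) be open. As in the proof that $b_p$ is supermultiplicative, each stage uses edges that have not been examined before.

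Put $r:=kr_0+\ell$. With probability at least $p^\ell e^{-(\alpha(p)+\eps/2)kR}$, we obtain an open path of length at most $r$ from $x$ to some $z\in W$, where $h(z)\ge h(x)+kR$ and every edge of the path satisfies $h(x)\le h(e)<h(z)$. The increments of $h$ along oriented edges take finitely many values, say $J$. So $h(z)-h(x)$ has at most $(r+1)^J$ possible values. For one of them, which we call $H$, we have $H\ge kR$ and
\[
\PP_p(\mathcal E_x)\ge p^\ell(kr_0+\ell+1)^{-J}e^{-(\alpha(p)+\eps/2)kR}.
\]
For large $k$ this is at least $e^{-(\alpha(p)+\eps)H}$.
\end{proof}

\begin{proposition}\label{prop:half}
If $(G,\Gamma)$ is not exceptional, then $\alpha(p)>1/2$ for all $p\in(0,p_h)$.
\end{proposition}

\begin{proof}
By \eqref{eq:strict}, it is enough to show that $\alpha(p)\ge1/2$ for every $p<p_h$ that satisfies the conclusion of Lemma \ref{lem:twoarm}. Fix such a $p$ and $\eps>0$. Take $r,H$ from Lemma \ref{lem:block}, and put $\beta:=\PP_p(\mathcal E_x)$.

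On $\mathcal E_x$, choose the \emph{successor} of $x$ uniformly among the vertices of $W$ at height $h(x)+H$ that are joined to $x$ in $Q_x$. We use independent extra randomness for each $x$. Let $\Pi(x,\cdot)$ be the law of the successor given $\mathcal E_x$. This is an ascending kernel. For a possible trajectory $\mathbf x=(x_0,\dots,x_n)$ of $\Pi$, let $\mathcal A(\mathbf x)$ be the event that $\mathcal E_{x_i}$ occurs with successor $x_{i+1}$ for every $i<n$. The sets $Q_{x_i}$ are disjoint, so
\begin{equation}\label{eq:traj}
\PP_p\big(\mathcal A(\mathbf x)\big)=\beta^n\prod_{i<n}\Pi(x_i,x_{i+1}).
\end{equation}
For fixed $x_0$ and $n$, these events are disjoint.

For $z\in W$, let $\mathcal N_z$ be the decreasing event that $B(z,r)$ is not connected to any vertex $v$ with
\[
d(z,v)>M-r\qquad\text{and}\qquad h(v)\ge h(z)-rt_0.
\]
The clusters meeting $B(z,r)$ are light, so they contain only finitely many vertices of height at least $h(z)-rt_0$. We can therefore fix $M>2r$ such that $\PP_p(\mathcal N_z)\ge1/2$. By Proposition \ref{prop:walks}, there are $x,y\in W$ with $\sum_ns_n^M(x,y)=\infty$.

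Consider trajectories $\mathbf x,\mathbf y$ of length $n$ from $x,y$ such that $d(x_i,y_j)>M$ for all $i,j$. The sets $T:=\bigcup_iB(x_i,r)$ and $T':=\bigcup_jB(y_j,r)$ are disjoint. The event $\{T\nlr T'\}$ does not depend on the edges inside $T$ or on those inside $T'$. So the three events $\mathcal A(\mathbf x)$, $\mathcal A(\mathbf y)$ and $\{T\nlr T'\}$ are independent.

Suppose that $B(x_i,r)\lr B(y_j,r)$. Then $\mathcal N_{x_i}$ fails if $h(x_i)\le h(y_j)$, and $\mathcal N_{y_j}$ fails otherwise. Hence, by the Harris inequality,
\[
\PP_p(T\nlr T')\ge\PP_p\Big(\bigcap_{i=0}^n\mathcal N_{x_i}\cap\mathcal N_{y_i}\Big)\ge4^{-n-1}.
\]
The three events together imply $S_{t_n}(x,y)$, where $t_n:=\min\{h(x),h(y)\}+nH$. Summing over $\mathbf x$ and $\mathbf y$, and using \eqref{eq:traj} and Lemma \ref{lem:twoarm}, we get
\[
4^{-n-1}\beta^{2n}s_n^M(x,y)\le\PP_p\big(S_{t_n}(x,y)\big)=O(e^{-nH}).
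\]
Since $s_n^M(x,y)$ is not summable, $\beta^2e^H\le4$. Thus $(1-2\alpha(p)-2\eps)H\le\log4$. Now let $H\to\infty$ and then $\eps\to0$.
\end{proof}

\section{A Criterion for Tiltability}\label{sec:criterion}

In this section we pass from the probability of reaching a given height to the expected number of vertices reached.

\begin{proposition}\label{prop:criterion}
Let $p\in(p_c,1)$. Suppose there are $\theta>1/2$ and $C<\infty$ such that $q_p(t)\le Ce^{-\theta t}$ for all $t>0$. Then $\chi_p<\infty$.
\end{proposition}

The difficulty is that a cluster might be very large without being high. Lemma \ref{lem:weight} rules this out. We first show that any large set is hit by many short open paths coming from above. Write $d_\omega$ for the graph distance in the open subgraph.

\begin{lemma}\label{lem:long}
Suppose $\chi_p<\infty$, and let $\Lambda:=\lceil e\chi_p\rceil$. For all $x\in V$ and all integers $k\ge0$,
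\[
\sum_y\PP_p\big(\Lambda k\le d_\omega(x,y)<\infty\big)\Delta(x,y)^{1/2}\le\chi_pe^{-k}.
\]
\end{lemma}

\begin{proof}
On a shortest open path of length at least $\Lambda k$ from $x$ to $y$, there are at least $\binom{\Lambda k}{k}\ge\Lambda^k$ ways to choose distinct vertices $u_1,\dots,u_k$ in order. For each choice, the connections $x\lr u_1,\ u_1\lr u_2,\dots,u_k\lr y$ occur disjointly. By the BK inequality, $\Lambda^k$ times the left side is at most $\chi_p^{k+1}$.
\end{proof}

For $K\subset V_{<t}$, let $J(K,t,N)$ be the number of edges that join a vertex of $K$ to a vertex $v\notin K$ from which there is an open path to $V_{\ge t}$ that avoids $K$ and has length at most $N$. It depends only on the edges with no endpoint in $K$.

\begin{lemma}\label{lem:hit}
For every $p>p_c$ there are $c,C_1$ such that for all $s\le t$ and all $K\subset V_{<t}$,
\[
\EE_p\big[J\big(K,t,C_1(1+t-s)\big)\big]\ge c\,e^{s-t}\,|K\cap L_{s,s+1}|.
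\]
\end{lemma}

\begin{proof}
By Theorem \ref{thm:known}(1), we may fix $p_0$ with $p_c<p_0<\min\{p,p_t\}$. Let $\Lambda:=\lceil e\chi_{p_0}\rceil$. We begin by working with $\omega=\omega_{p_0}$. Each cluster $\mathcal C$ is light, so the set $\tp(\mathcal C)$ of its highest vertices is finite and nonempty. Let $h^*(\mathcal C)$ be their height. For an integer $n\ge1$, define
\[
Y_n(\mathcal C):=\big\{z\in\mathcal C:\ n\le h^*(\mathcal C)-h(z)<n+t_0,\ d_\omega(z,\tp(\mathcal C))\le\Lambda n\big\},
\]
and let $\varphi_n(z):=\one_{\{z\in Y_n(C(z))\}}/|Y_n(C(z))|$.

An infinite light cluster has arbitrarily low vertices, so it has a vertex that satisfies the height condition in the definition of $Y_n$. By Lemma \ref{lem:long}, the probability that $x$ is a highest vertex of an infinite cluster with $Y_n=\emptyset$ is at most $\chi_{p_0}e^{-n}e^{(n+t_0)/2}$, which tends to zero. Infinite clusters exist at $p_0$. So there are $c_0>0$ and $n_0$ such that, for $n\ge n_0$, the function
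\[
f(x,z):=\EE_{p_0}\left[\frac{\one_{\{x\in\tp(C(z))\}}}{|\tp(C(z))|}\varphi_n(z)\right]
\]
satisfies $\mathbb E\sum_zf(\rho,z)\ge c_0$. By \eqref{eq:tmtp}, $c_0\le e^{n+t_0}\,\mathbb E\,\EE_{p_0}[\varphi_n(\rho)]$. Hence there is an orbit $O_n$ on which $\EE_{p_0}[\varphi_n(z)]\ge ce^{-n}$.

Take $n:=n_0+\lceil t-s+\ell t_0\rceil$. Let $Z$ be the set of vertices of $O_n$ within distance $\ell$ of $K\cap L_{s,s+1}$. By Lemma \ref{lem:paths}(2), $|Z|\ge c|K\cap L_{s,s+1}|$. The number of clusters $\mathcal C$ with $Y_n(\mathcal C)\cap Z\ne\emptyset$ is at least $\sum_{z\in Z}\varphi_n(z)$, so its mean is at least $ce^{s-t}|K\cap L_{s,s+1}|$.

In each such cluster, choose an open path of length at most $\Lambda n$ from a highest vertex to a vertex $z\in Y_n(\mathcal C)\cap Z$. It starts at height at least $h(z)+n\ge t$. Extend it by a path of length at most $\ell$ from $z$ to $K$. Given $\omega_{p_0}$, the extended path is open in $\omega_p$ with probability at least $(p-p_0)^\ell$. In that case, the edge by which it first enters $K$ is counted by $J(K,t,\Lambda n+\ell)$ for $\omega_p$. The paths before extension are vertex-disjoint, so any given edge belongs to a bounded number of the extended paths. The lemma follows.
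\end{proof}

\begin{lemma}\label{lem:weight}
For every $p\in(p_c,1)$ there is $C$ such that for all $x\in V$ and $s\le t$,
\[
\EE_p\big[|C(x)\cap L_{s,s+1}|\,;\,x\nlr V_{\ge t}\big]\le C(1+t-s)\,e^{t-s}\,\PP_p(x\lr V_{\ge t}).
\]
\end{lemma}

\begin{proof}
Let $N:=C_1(1+t-s)$. Conditioning on $C(x)$ and using Lemma \ref{lem:hit}, we see that the left side is at most
\[
Ce^{t-s}\,\EE_p\big[J(C(x),t,N)\,;\,x\nlr V_{\ge t}\big].
\]
Suppose that $x\nlr V_{\ge t}$ in $\omega$, and that the edge $e$ from $u\in C(x)$ to $v\notin C(x)$ is counted by $J(C(x),t,N)$. In $\omega':=\omega\cup\{e\}$ we have $x\lr V_{\ge t}$, and every simple open path from $x$ to $V_{\ge t}$ crosses $e$ from $u$ to $v$. Moreover $d_{\omega'}(v,V_{\ge t})\le N$. So $e$ is among the last $N+1$ edges of every shortest $\omega'$-open path from $x$ to $V_{\ge t}$. Thus a given $\omega'$ arises from at most $N+1$ edges $e$. Summing over $e$, we obtain
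\[
\EE_p\big[J(C(x),t,N)\,;\,x\nlr V_{\ge t}\big]\le\frac{1-p}{p}(N+1)\,\PP_p(x\lr V_{\ge t}).\qedhere
\]
\end{proof}

Lemma \ref{lem:weight} concerns a cluster that is required to stay low. To remove this requirement we use an inhomogeneous version of Vanneuville's stochastic comparison \cite{Van}.

\begin{lemma}\label{lem:comparison}
Let $p\in(0,1)$ and $A\subset V$, and put $g(y):=\PP_p(y\lr A)$. Let $G'$ be a subgraph of $G$ on which $g\le1/2$. Let $\tau'$ be the two-point function on $G'$ for the parameters $p_e:=p(1-\max_{y\in e}g(y))$. Then
\[
\tau'(x,y)\le2\,\PP_p(x\lr y,\ x\nlr A).
\]
\end{lemma}

\begin{proof}
Explore the cluster of $x$ in $G'$ under $\PP_p(\,\cdot\mid x\nlr A)$, using a fixed enumeration of the edges. If $S$ is the set of vertices found so far, reveal the first unrevealed edge $e$ of $G'$ that joins $S$ to a vertex $z\notin S$. Let $a$ and $a'$ be the $\PP_p$-probabilities that $S$ and $S\cup\{z\}$, respectively, are not joined to $A$ by unrevealed edges of $G$ other than $e$. By the Harris inequality, $a(1-g(z))\le a'\le a$. So the conditional probability that $e$ is open is
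\[
\frac{pa'}{pa'+(1-p)a}\ge p(1-g(z))\ge p_e.
\]
Realize the exploration by declaring $e$ open when $U_e$ is at most this conditional probability. Every edge of $G'$ that leaves the final set $S$ is eventually revealed to be closed, and so has $U_e>p_e$. Hence $S$ contains the cluster of $x$ in $\{e\in G':U_e\le p_e\}$. This gives $\tau'(x,y)\le\PP_p(x\lr y\mid x\nlr A)$, and $\PP_p(x\nlr A)\ge1/2$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:criterion}]
\textit{Step 1}: Connections inside a lower half-space.
Let $G'$ be the subgraph induced by $V_{<0}$, let $t\ge1$ be large, and take $A=V_{\ge t}$ in Lemma \ref{lem:comparison}. By \eqref{eq:minmax} and the hypothesis,
\[
g(y)\le Ce^{-\theta t}w(y)^\theta\le1/2\qquad(y\in V_{<0}).
\]
Split $V_{<0}$ into the layers $L_{-k,-k+1}$, $k\ge1$. Lemmas \ref{lem:comparison} and \ref{lem:weight} give, for $x\in V_{<0}$,
\begin{equation}\label{eq:first}
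\sum_y\tau'(x,y)w(y)^{2\theta}\le C\sum_{k\ge1}e^{-2\theta k}(1+t+k)e^{t+k}g(x)\le Cte^{(1-\theta)t}w(x)^\theta.
\end{equation}
The series converges because $2\theta>1$.

Now let $D$ be the matrix in \eqref{eq:resolvent}. We have $\delta_e\le(1-p)^{-1}\max_{y\in e}g(y)$, so $Dw^\theta\le Ce^{-\theta t}w^{2\theta}$ on $V_{<0}$. Together with \eqref{eq:first}, this gives
\[
\tau'Dw^\theta\le Cte^{(1-2\theta)t}w^\theta,
\]
where $C$ does not depend on $t$. Since $\theta>1/2$, we can fix $t$ so large that $\tau'Dw^\theta\le w^\theta/2$. Then \eqref{eq:resolvent} and \eqref{eq:first} yield
\begin{equation}\label{eq:halfspace}
\sum_y\PP_p(x\lr y\text{ inside }V_{<0})\,w(y)^{2\theta}\le Cw(x)^\theta\qquad(x\in V_{<0}).
\end{equation}
Neither $t$ nor this constant depends on the normalization of $w$.

\smallskip
\textit{Step 2}: General connections.
Let $\tau^\uparrow(x,v):=\PP_p(x\lr v\text{ inside }V_{\le h(v)})$, which is zero unless $h(x)\le h(v)$. Given $x$ and an integer $n\ge1$, normalize $w$ so that $h(x)=-n$. Then \eqref{eq:halfspace} shows that
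\[
\sum_{v:\ n-1\le h(v)-h(x)<n}\tau^\uparrow(x,v)\le Ce^{-\theta n}.
\]
As $\theta>1/2$, the sum $\sum_v\tau^\uparrow(x,v)\Delta(x,v)^{1/2}$ is bounded in $x$. Applying \eqref{eq:tmtp} to its summand, we see that $\sum_y\tau^\uparrow(y,v)\Delta(v,y)^{1/2}$ is bounded in $v$. Finally, cut a simple open path from $x$ to $y$ at a highest vertex. The BK inequality gives
\[
\tau_p(x,y)\Delta(x,y)^{1/2}\le\sum_v\tau^\uparrow(x,v)\Delta(x,v)^{1/2}\,\tau^\uparrow(y,v)\Delta(v,y)^{1/2}.
\]
Summing over $y$ shows that $\chi_p<\infty$.
\end{proof}

\section{Proofs of the Main Theorems}\label{sec:proofs}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By Lemma \ref{lem:pt}, $p_t<1$ in all cases.

Suppose $(G,\Gamma)$ is exceptional. An infinite quasi-transitive graph that is quasi-isometric to a tree has more than one end, and so has $p_u=1$ (see \cite{BS} or \cite[Chapter 7]{LP}). By Theorem \ref{thm:known}(3), $p_h=1$.

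Suppose now that $(G,\Gamma)$ is not exceptional. Let $p_c<p<p'<p_h$. Proposition \ref{prop:half} gives $\alpha(p')>1/2$, and Lemma \ref{lem:sprinkle} gives $q_p(t)\le Ce^{-\alpha(p')t}$. By Proposition \ref{prop:criterion}, $\chi_p<\infty$. Hence $p_h\le p_t$, and so $p_h=p_t$.

Since $p_h>p_c$, there are infinite clusters at $p_h$. Their number is a.s.\ $1$ or a.s.\ $\infty$ \cite[Theorem 7.5]{LP}. If it were $1$, the Harris inequality would bound $\tau_{p_h}$ away from zero, contrary to Lemma \ref{lem:pt}. So there are infinitely many, and they are light by Theorem \ref{thm:known}(2).
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:pu}]
The equalities, and the statement about $p_u$, follow from Theorem \ref{thm:main}(2) and parts (1) and (3) of Theorem \ref{thm:known}. If $p<p_u$, then $\chi_p<\infty$. Given $x,y$, we may assume that $\Delta(x,y)\ge1$. Lemma \ref{lem:long} then gives $\tau_p(x,y)\le\chi_pe^{-\lfloor d(x,y)/\Lambda\rfloor}$.
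\end{proof}

For Theorem \ref{thm:exponent} we need \eqref{eq:weakglue} without the sprinkling. This inequality was conjectured by Kozma and Nitzan \cite{KN} and proved in 2026. See \cite{OAIc} for a proof and its history, and \cite{BR,Gouere} for further accounts. The form below is the Bernoulli case of \cite[Corollary 1]{JLS}; that paper also applies it to point-to-plane connections.

\begin{theorem}[Kozma--Nitzan inequality]\label{thm:KN}
For Bernoulli bond percolation on a finite graph, a vertex $x$ and nonempty vertex sets $A,B$,
\[
\PP_p(x\lr B)\ge\PP_p(x\lr A)\min_{z\in A}\PP_p(z\lr B).
\]
\end{theorem}

The inequality extends to $G$, with an infimum in place of the minimum. Indeed, for finite $A$ it follows by exhausting $G$ with finite subgraphs, and then one exhausts a general $A$ with finite subsets.

\begin{proof}[Proof of Theorem \ref{thm:exponent}]
Theorem \ref{thm:KN} with $A=V_{\ge h(x)+s}$ and $B=V_{\ge h(x)+s+t}$ gives
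\begin{equation}\label{eq:supermult}
q_p(s+t)\ge q_p(s)q_p(t).
\end{equation}
Let $\lambda>0$ and $p<p_c(\lambda)$. By \eqref{eq:supermult} and Markov's inequality, $q_p(t)^k\le q_p(kt)\le Ce^{-\lambda kt}$ for all $k$. So $q_p(t)\le e^{-\lambda t}$, and by left-continuity
\begin{equation}\label{eq:lambda}
q_{p_c(\lambda)}(t)\le e^{-\lambda t}\qquad(t>0).
\end{equation}

From now on let $p=p_t\in(p_c,1)$. By \eqref{eq:supermult} and Fekete's lemma, the limit $\theta:=-\lim_{t\to\infty}t^{-1}\log q_p(t)$ exists, and $q_p(t)\le e^{-\theta t}$ for all $t$. By \eqref{eq:lambda}, $\theta\ge1/2$. If $\theta>1/2$, then Proposition \ref{prop:criterion} gives $\chi_{p_t}<\infty$, contrary to Lemma \ref{lem:pt}. Hence $\theta=1/2$. Using \eqref{eq:minmax}, we get
\begin{equation}\label{eq:height}
e^{-t/2-o(t)}\le\PP_{p}\big(x\lr V_{\ge h(x)+t}\big)\le Ce^{-t/2}.
\end{equation}
This proves the statements about $\sup_{y\in C(x)}m(y)$. Comparing \eqref{eq:height} with \eqref{eq:lambda} shows that $p_c(\lambda)<p_t$ for $\lambda>1/2$. The case $\lambda<1/2$ follows from $p_c(\lambda)=p_c(1-\lambda)$.

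The total weight of a cluster is at least its largest weight, so only the upper bound on the tail of the total weight remains. For an integer $t\ge1$, put
\[
f_t(x,y):=\PP_p\big(x\lr y,\ x\nlr V_{\ge h(x)+t}\big).
\]
Apply Lemma \ref{lem:weight} and \eqref{eq:height} to the $t$ layers between heights $h(x)$ and $h(x)+t$. This gives
\[
\sum_{y:\,h(y)\ge h(x)}f_t(x,y)\Delta(x,y)\le Ct^2e^{t/2}.
\]
For the lower vertices we use \eqref{eq:tmtp} first, and then the same two estimates:
\begin{align*}
\mathbb E\sum_{y:\,h(y)<h(\rho)}f_t(\rho,y)\Delta(\rho,y)
&=\mathbb E\sum_{y:\,h(y)>h(\rho)}f_t(y,\rho)\\
&\le\sum_{j\ge0}\mathbb E\,\EE_p\big[|C(\rho)\cap L_{h(\rho)+j,\,h(\rho)+j+1}|\,;\,\rho\nlr V_{\ge h(\rho)+j+1+t}\big]\\
&\le C\sum_{j\ge0}te^{t}e^{-(j+t)/2}\le Cte^{t/2}.
\end{align*}
Thus $\sum_yf_t(x,y)\Delta(x,y)\le Ct^2e^{t/2}$ for every $x$. By \eqref{eq:height} and Markov's inequality,
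\[
\PP_p\Big(\sum_{y\in C(x)}\Delta(x,y)\ge k\Big)\le Ce^{-t/2}+Ct^2e^{t/2}/k.
\]
Taking $t=\lceil\log k\rceil$ completes the proof.
\end{proof}

\section{Examples and questions}\label{sec:examples}

\subsection{Trees}
A regular tree of degree at least $3$, with the group fixing one of its ends, is exceptional. So is the grandparent graph with its full automorphism group. On the other hand, a tree with a nonamenable group $\Gamma$ falls under Theorem \ref{thm:main}(2). The equality $p_h=p_t$ was previously obtained by explicit computation for groups preserving certain partial orientations of a tree; see \cite[Section 8.1]{H20} and \cite[Section 7.2]{Tang}.

\subsection{Diestel--Leader graphs}
Let $G=DL(k,n)$ with $2\le k<n$, and let $\Gamma=\Aut(G)$. The graph is one-ended, and $\Gamma$ is transitive, amenable and nonunimodular. Every set $L_{s,t}$ induces a subgraph with finite components, so percolation on these subgraphs, which is the main tool in \cite{Timar,Tang}, gives no upper bound on $p_h$. By Corollary \ref{cor:pu}, $p_u=p_{2\to2}<1$ and there are infinitely many infinite clusters at $p_u$.

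\subsection{One-ended graphs}
A one-ended graph is never part of an exceptional pair. For example, if $G'$ is any infinite connected quasi-transitive graph, then Theorem \ref{thm:main}(2) applies to $G\times G'$ with the group $\Gamma\times\Aut(G')$.

Benjamini and Schramm \cite{BS} asked whether one-ended quasi-transitive graphs have $p_u<1$. The answer is yes for every graph with a closed, amenable, quasi-transitive group of automorphisms. If the group is nonunimodular, this is part of Corollary \ref{cor:pu}. If it is unimodular, then the graph is amenable, and $p_u=p_c<1$ by \cite{DGRSY}.

\medskip
Theorem \ref{thm:exponent} determines the exponents, but its lower bounds come from Fekete's lemma and give no rate.

\begin{question}
Are both probabilities in Theorem \ref{thm:exponent} of order $k^{-1/2}$, up to constant factors?
\end{question}

Corollary \ref{cor:pu} uses the symmetries of the graph, and these can be lost when edges are added.

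\begin{question}
Let $G$ be as in Corollary \ref{cor:pu}. Does $p_u=p_{2\to2}$ hold on every quasi-transitive graph that is quasi-isometric to $G$?
\end{question}

\end{document}
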